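\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{application}[theorem]{Application}
\newtheorem*{thmmain}{Theorem \ref{Tmain}}
\newtheorem*{thmconn}{Theorem \ref{Tconn}}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\M}{\mathcal M}
\newcommand{\Mb}{\overline{\mathcal M}}
\newcommand{\A}{\mathcal A}
\newcommand{\N}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cB}{\mathcal B}
\newcommand{\cO}{\mathcal O}
\newcommand{\EE}{\mathbb E}
\newcommand{\DD}{\mathbb D}
\newcommand{\HH}{\mathbb H}
\newcommand{\KK}{\mathbb K}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\FF}{\mathbb F}
\newcommand{\ct}{{\rm ct}}
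\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\codim}{codim}
\renewcommand{\labelenumi}{(\alph{enumi})}
\newcommand{\step}[1]{\par\medskip\noindent{\bf #1}}

\begin{document}

\title[Non-abelian monodromy of the $p$-rank strata]{Non-abelian monodromy of the $p$-rank strata of the moduli space of curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $g\ge 3$. In every characteristic $p>0$, we prove that the $p$-rank strata of every connected finite \'etale cover of $\M_g$ are irreducible. Hence the fundamental group of each stratum $\M_g^f$ surjects onto that of $\M_g$, and every local system on $\M_g$ keeps its full monodromy on $\M_g^f$. Achter and Pries treated the local system of $\ell$-power torsion points of the Jacobian. A main step is to show that the $p$-rank zero locus stays connected in every finite cover of $\Mb_g$, however ramified. We apply the result to unramified Galois covers of curves of given $p$-rank and to curves over finite fields.
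\end{abstract}

\maketitle

\section{Introduction}

Let $k$ be an algebraically closed field of characteristic $p>0$, and let $C/k$ be a smooth projective curve of genus $g$. The group $\Pic^0(C)[p](k)$ is an $\FF_p$-vector space of dimension at most $g$, and this dimension is the $p$-rank of $C$. The curves of $p$-rank $f$ form a locally closed substack $\M_g^f$ of codimension $g-f$ in the moduli stack $\M_g$. If $X$ maps to $\M_g$, we write $X^f$ for the preimage of $\M_g^f$.

Achter and Pries \cite[Thm.\ 4.5]{AP08} showed that, for $g\ge3$ and $\ell\ne p$, each irreducible component of $\M_g^f$ has $\ell$-adic monodromy group $\Sp_{2g}(\ZZ_\ell)$. In other words, one particular quotient of $\pi_1(\M_g)$ cannot distinguish a stratum from the whole moduli space. The group $\pi_1(\M_g)$ is far larger than its symplectic quotients. For instance, it acts by outer automorphisms on the prime-to-$p$ fundamental group of the curve, and the Jacobian sees only the abelianization of that group. In this paper we prove that no quotient of $\pi_1(\M_g)$ distinguishes a stratum.

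\begin{thmmain}
Let $p$ be any prime, let $g\ge3$ and let $0\le f\le g$. If $X\to\M_g$ is a connected finite \'etale cover, then $X^f$ is irreducible. Consequently, for every nonempty open substack $S\subset\M_g^f$, the homomorphism
\[
\pi_1(S)\longrightarrow\pi_1(\M_g)
\]
is surjective.
\end{thmmain}

The cover is not assumed to be tame, to have degree prime to $p$, or to lift to characteristic zero. The bound on $g$ is sharp (Remark \ref{Rgenus2}). Allowing open substacks strengthens the statement, since $p$-rank strata need not be unibranch.

\paragraph{Applications:}
In Section \ref{Sapp} we deduce the following, for $g\ge 3$ and $0\le f\le g$.
\begin{description}
\item{(i)} If $p\nmid |G|$, the unramified $G$-covers of curves of genus $g$ and $p$-rank $f$ form one irreducible family for each topological type (\ref{Ahurwitz}).
\item{(ii)} Restriction from $\M_g$ to $\M_g^f$ is injective on the first cohomology of every local system (\ref{Acoh}).
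\item{(iii)} Over large finite fields, the Frobenius class of a curve in a given geometrically connected Galois \'etale cover of $\M_g$ is asymptotically independent of its $p$-rank (\ref{Acheb}).
\end{description}

The closest earlier result is the theorem of \cite{AP08}, which builds on Chai's work on Hecke-stable subvarieties of $\A_g$ \cite{Chai}. Large symplectic monodromy is also known for divisors in $\M_g$, by Hain \cite{Hain12} in characteristic zero and by Luo and Watanabe \cite{LW} in characteristic $p$. For the trivial cover, irreducibility is the subject of \cite[Question 3.8]{AP08}; our concern is what happens in an arbitrary cover. The induction in \cite{AP08} rests on the subgroup structure of $\Sp_{2g}(\ZZ/\ell)$. We use no information on the Galois group of $X$, and rely on connectedness theorems instead.

The proof reduces to the case $f=0$, and then has a global part and a local part. The global part, in Section \ref{Sboundary}, is valid for ramified covers as well and may be of separate interest.

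\begin{thmconn}
Let $g\ge2$, and let $Y\to\Mb_g$ be a proper surjective morphism with $Y$ integral. Then the $p$-rank zero locus of $Y$ is connected.
\end{thmconn}

To prove this we continue a branch of $Y$ from $\Mb_g^0$ to the boundary divisor $\Delta_1$, and from there to $\Delta_0$, where the Hodge index theorem applies. The difficulty is that $\Mb_g^0$ does not meet $\Delta_0$. It is overcome by a Koecher principle for formal modular forms (Proposition \ref{Pkoecher}), suggested by the use of slope bounds for formal Fourier--Jacobi series in \cite{BR}.

The local part, in Section \ref{Slocal}, controls the branches of the strata. Ekedahl and van der Geer \cite{EvdG} compared strata in a flag bundle over $\A_g$ with Schubert varieties, and deduced irreducibility from normality and connectedness. We show that their comparison remains valid on $\M_g^0$ outside codimension two (Proposition \ref{Ptrans}). The argument differentiates pencils of exact differentials along Schiffer variations, in the spirit of Arbarello and Cornalba \cite{AC}. In Section \ref{Smono} the two parts are combined by intersecting with a diagonal, as in Fulton and Hansen \cite{FH}.

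\section{Background}

\subsection{Moduli spaces}\label{Smoduli}

Until Section \ref{Sapp}, all stacks are Deligne--Mumford stacks over $k$. Let $\Mb_{g;r}$ be the stack of stable curves of genus $g$ with $r$ marked points. Let $\A_g$ be the stack of principally polarized abelian varieties, and let $\A_g^*$ be its minimal compactification. A superscript $\ct$ denotes the locus of curves of compact type. The Torelli map extends to $\Mb_g\to\A_g^*$, and the Hodge class $\lambda$ is ample on $\A_g^*$ \cite[Ch.\ V]{FC}. We use the standard classes $\psi_i$, $\delta_i$ and $\kappa_1$, and often write line bundles additively. The class $\kappa_1=12\lambda-\sum\delta_i$ is ample on $\Mb_g$ \cite{Mumford}.

A \emph{cover} of an integral stack is a finite surjective representable morphism to it from an integral normal stack. If $g\ge3$, covers of $\Mb_g$ correspond to finite extensions of its function field.

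We use Grothendieck's connectedness theorem \cite[XIII.2.1]{SGA2}. If $R$ is a complete noetherian local domain of dimension $n$, and $I\ne R$ is an ideal with $r$ generators, then $\Spec R/I$ cannot be disconnected by removing a closed subset of dimension less than $n-r-1$. Applied to cones, it shows that an effective ample divisor on a normal projective threefold cannot be disconnected by removing finitely many points.

\subsection{The $p$-rank}\label{Sprank}

The $p$-rank of a semiabelian variety is the $p$-rank of its abelian part plus its toric rank. This defines the strata $S^f$ for any stack $S$ over $\Mb_g$ or $\A_g^*$. The stratum $\Mb_g^0$ is closed and lies in $\M_g^\ct$. For $g\ge2$ the following facts are known.
\begin{itemize}
\item In a family of abelian varieties over an integral base, the locus where the $p$-rank drops is empty or of pure codimension one \cite[Lemma 1.6]{Oort}. We refer to this as purity.
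\item The stratum $\Mb_g^f$ is nonempty of pure dimension $2g-3+f$, and $\M_g^f$ is dense in it (\cite[Thm.\ 2.3]{FvdG}, \cite[Lemma 3.2]{AP08}).
\item The stratum $\Mb_g^0$ is connected. If $f\ge1$, the closure of each irreducible component of $\M_g^f$ contains a component of $\M_g^{f-1}$ \cite[Sec.\ 4.3]{AP14}.
\end{itemize}

For a principally polarized abelian scheme, let $\HH$ be the first de Rham cohomology, with its symplectic form and Gauss--Manin connection $\nabla$. Let $\EE\subset\HH$ be the Hodge bundle. The Verschiebung $V:\HH\to\EE^{(p)}$ is surjective, and is horizontal for the canonical connection on $\EE^{(p)}$. Its kernel $\DD$ is a horizontal Lagrangian subbundle. At a point of the base, put
\[
\KK=\EE\cap\DD,\qquad a=\dim\KK .
\]
For the Jacobian of a smooth curve $C$, one has $\EE=H^0(\omega_C)$. The restriction of $V$ to $\EE$ is the Cartier operator, and $\KK$ is the space of exact regular differentials.

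The Kodaira--Spencer map sends a tangent vector $\theta$ to the form $\langle\nabla_\theta\,\cdot\,,\cdot\rangle$ on $\EE$. It identifies the tangent space of $\A_g$ with the space $(\Sym^2\EE)^\vee$ of symmetric bilinear forms. The codifferential of the Torelli map is the multiplication $\mu:\Sym^2\EE\to H^0(\omega_C^{2})$.

\subsection{Clutching maps}\label{Sclutch}

Clutching maps are finite and unramified \cite[Cor.\ 3.9]{Knudsen}. They are thus closed immersions \'etale locally, and so have infinitesimal neighborhoods. The conormal bundle of a clutching map is a sum of line bundles, one for each glued node. The class of this line bundle is the sum of the two $\psi$ classes at the node.

An \emph{elliptic tail} is a connected unmarked subcurve of arithmetic genus one which meets the rest of the curve in one point. Suppose $g\ge3$. The divisors $\Delta_1$ and $\Delta_0$ of $\Mb_g$ are the images of
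\[
\N=\Mb_{1;1}\times\Mb_{g-1;1}\qquad\text{and}\qquad\N'=\Mb_{g-1;2}.
\]
Chains of $g$ curves of genus one are parametrized by
\[
\N_0=\Mb_{1;1}\times(\Mb_{1;2})^{g-2}\times\Mb_{1;1}.
\]
Let $j_1,\dots,j_g$ be their $j$-invariants. For $1\le i\le g-1$, let $\N_i$ be obtained by smoothing the $i$th node of the chain. Thus the $i$th and $(i+1)$st factors of $\N_0$ are replaced by $\Mb_{2;2}$, or by $\Mb_{2;1}$ if $i\in\{1,g-1\}$. Each map $\N_i\to\Mb_g$ factors through $\N$, since at least one end of the chain is still an elliptic tail.

\section{The $p$-rank zero stratum and the boundary}\label{Sboundary}

\subsection{Universal connectedness}

Let $\cS$ be an integral proper stack. A nonempty closed subset $Z\subset\cS$ is \emph{universally connected} if its preimage is connected under every proper surjection $Y\to\cS$ with $Y$ integral. This notion is closely related to the property G3 of formal geometry; see \cite{BS}. By normalization and Stein factorization, it suffices to test covers. If $\cS=\Mb_g$ with $g\ge3$, it suffices to test Galois covers, since purely inseparable covers are homeomorphisms. Universal connectedness is preserved by taking preimages under surjections of integral proper stacks.

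By an \emph{\'etale space} over $\cS$ we mean a representable separated \'etale morphism $U\to\cS$ of finite type. Two sections of $U$ over a connected base are equal as soon as they agree at one point.

Suppose $\cS$ is smooth and connected. A rational section of $U$ is then the same as a connected component of $U$ which maps isomorphically onto an open substack of $\cS$. We call the complement of this open substack the \emph{polar locus}. It commutes with pullback to any smooth connected stack whose image it does not contain. A section over a connected closed subset $Z$ which agrees with the rational section at one point lies in the same component of $U$. In that case $Z$ misses the polar locus.

\begin{lemma}\label{Lsections}
Let $\cS$ be a smooth connected proper stack.
\begin{enumerate}
\item Let $U\to\cS$ be an \'etale space, and let $Z\subset\cS$ be universally connected. Then every section of $U$ over $Z$ extends to a rational section over $\cS$.
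\item Let $\cS'\to\cS$ be proper with connected geometric fibers and with a section $e$, and let $U\to\cS'$ be an \'etale space. Suppose given a section of $U$ over the fiber at $s\in\cS(k)$, and a section along $e$ near $s$, which agree at $e(s)$. Then they extend to a section over the preimage of an open neighborhood of $s$.
\item Let $\pi:Y\to\Mb_g$ be a cover, with \'etale locus $U\subset Y$. Every section of $Y$ over a completed strict local ring $R$ of $\Mb_g$ lands in $U$. If $\cS\to\Mb_g$ is a clutching map, the polar locus of a rational section of $U$ over $\cS$ is empty or of pure codimension one.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The component of $U$ which contains the section is open in a cover $Y\to\cS$. The image of the section is open and closed in the preimage of $Z$ in $Y$, so it is the whole preimage. Hence $Y$ has degree one.

(b) By proper base change, the section over the fiber extends over a connected \'etale neighborhood of $s$. The extension agrees with the given section along $e$. Since the fibers are connected, this property determines it. It therefore descends to the image of the neighborhood.

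(c) The scheme $Y_R$ is normal and finite over $R$. A section is therefore a connected component, and $\pi$ is \'etale along it.

For the second assertion, work near a point where the polar locus has codimension at least two. Away from the polar locus, the section lifts uniquely to each infinitesimal neighborhood $\cS_r$ of $\cS$, and gives an algebra homomorphism $\pi_*\cO_Y\to\cO_{\cS_r}$. Since $\cS_r$ is Cohen--Macaulay, these homomorphisms extend across the polar locus. In the limit they give a section over the completed local ring, and this lands in $U$.
\end{proof}

\begin{lemma}\label{Ldelta0}
If $g\ge3$, then $\Delta_0\subset\Mb_g$ is universally connected.
\end{lemma}

\begin{proof}
We first compute an intersection number, which is independent of the characteristic. Put $v_{h,r}=\int_{\Mb_{h;r}}e^{\kappa_1}$ and $\Sigma=\sum_{i=1}^{g-2}v_{i,2}\,v_{g-1-i,2}$. An identity of Liu and Xu, which is \cite[Sec.\ 2, (Ia)]{MZ} with $n=0$, states that
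\[
\int_{\N'}\psi_1e^{\kappa_1}=\tfrac1{12}v_{g-2,4}+\tfrac12\Sigma .
\]
The pullback of $\delta_0$ to $\N'$ is $-\psi_1-\psi_2+\delta_0+\sum_{i=1}^{g-2}\delta_{i,\{1\}}$. Here $\delta_{i,\{1\}}$ parametrizes curves with a node separating the two marked points, the first of which lies on the side of genus $i$. Since $\kappa_1$ is additive under clutching,
\[
2\int_{\Mb_g}\delta_0^2\,e^{\kappa_1}
=-\tfrac16v_{g-2,4}-\Sigma+\tfrac12v_{g-2,4}+\Sigma=\tfrac13v_{g-2,4}>0 .
\]

Now let $Y\to\Mb_g$ be a Galois cover. Write the pullback of $\Delta_0$ as $D_1+\dots+D_r$, where the $D_i$ are Cartier divisors with connected disjoint supports. The Galois group permutes them transitively. For the form $(D,D')\mapsto D\cdot D'\cdot\kappa_1^{3g-5}$, the $D_i$ are therefore orthogonal and have equal positive squares. The Hodge index theorem on the coarse space of $Y$ gives $r=1$.
\end{proof}

\begin{lemma}\label{Ldivisors}
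Let $h\ge2$. The only prime divisor of $\Mb_{h;1}$ which misses $\Mb_{h;1}^0$ is $\Delta_0$.
\end{lemma}

\begin{proof}
The image of such a divisor in $\Mb_h$ is a prime divisor $D$ which misses $\Mb_h^0$. Clearly $D\ne\Delta_i$ for $i\ge1$. Suppose that $D$ meets $\M_h$.

Let $M^*$ be the normal variety, finite over $\A_h^*$, in the Stein factorization of $\Mb_h\to\A_h^*$. By \cite{Moriwaki}, the group $\Pic(\Mb_h)_{\mathbb Q}$ is spanned by $\lambda$ and the $\delta_i$. All boundary divisors are contracted in $M^*$, except for $\Delta_1$ when $h=2$, in which case $10\lambda=\delta_0+2\delta_1$. Thus $\lambda$ spans the rational divisor class group of $M^*$, and the image of $D$ is an ample $\mathbb Q$-Cartier divisor. It meets $(M^*)^0$, which is complete of positive dimension. This is a contradiction.
\end{proof}

\subsection{Genus two}

\begin{lemma}\label{Lbase}
The stratum $\Mb_2^0$ is universally connected in $\Mb_2$.
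\end{lemma}

\begin{proof}
By Stein factorization, it suffices to show that $Y^0$ is connected when $Y$ is a normal projective threefold, finite over the minimal compactification of a level cover of $\A_2$. The locus $D\subset Y$ of $p$-rank at most one is the zero set of the Hasse invariant, a section of $\lambda^{p-1}$. By Section \ref{Smoduli}, any two components of $D$ are joined by a sequence of components in which consecutive members share a curve. Let $S$ be the normalization of a component of $D$. It is enough to show that $S^0$ supports an effective ample divisor, for then $S^0$ is connected and meets every curve in $S$.

Outside a finite set, $S$ parametrizes abelian surfaces with $a=1$. There the symplectic form gives an exact sequence
\[
0\to\KK\to\EE\xrightarrow{V}\EE^{(p)}\to\KK^\vee\to0 .
\]
So $Q=\EE/\KK$ satisfies $Q^2\cong\lambda^{p+1}$. The map $Q\to Q^{(p)}$ induced by $V$ vanishes exactly where the $p$-rank is zero. Its square is a section of $\lambda^{p^2-1}$, and extends to $S$ by normality. The zero set of this section and $S^0$ differ by a finite set. Both have pure dimension one, the latter by purity, so they are equal.
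\end{proof}

\begin{lemma}\label{Lorder}
Let $w$ and $n$ be integers, and let $b_1,b_2\ge0$ be integers.
\begin{enumerate}
\item A nonzero section of $w\lambda+b_1\psi_1+b_2\psi_2$ on $\M_{2;2}^\ct$ vanishes along $\delta_{1,\{1\}}$ to order at most $(b_1+b_2)/2+w/5$. The same bound, with $b_2=0$, holds along $\delta_1$ on $\M_{2;1}^\ct$.
\item A nonzero section of $w\lambda-n\delta_0+b_1\psi_1$ on $\Delta_0\subset\Mb_{2;1}$ vanishes to order at most $b_1+2n$ along the locus of curves with a singular elliptic tail.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The second assertion follows from the first by pullback. Write $\delta=\delta_{1,\{1\}}$, and let $c$ be the order of vanishing. The boundary of $\A_2^*$ has codimension two, so there is a smooth complete curve $T\to\M_2^\ct$, with $\deg\lambda>0$, through a general point. We work on the threefold $T\times_{\M_2^\ct}\M_{2;2}^\ct$, on which the section is nonzero.

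Map this threefold to the relative Jacobian by $(C;x,y)\mapsto[x-y]$. Let $\eta$ be the pullback of $2\theta$, where $\theta$ is the symmetric theta class which is trivial on the zero section. Hain's formula \cite[Sec.\ 11]{Hain13}, which passes to characteristic $p$ by specialization, reads
\[
\eta=\psi_1+\psi_2-\delta .
\]
Since $\theta$ is relatively ample and $[m]^*\theta=m^2\theta$, the class $\theta$ is nef and $\theta^3=0$. So $\eta$ is nef and $\eta^3=0$. By symmetry, $\eta^2\psi_1=\eta^2\psi_2=\eta^2\delta/2$.

The pullback of $\delta_1=5\lambda$ from $T$ is the sum of $\delta$ and a divisor whose image in the Jacobian has dimension one. Hence $\eta^2\delta=5\eta^2\lambda$. This number is positive, because the difference map of a smooth curve of genus two is surjective. The bound now follows from $\eta^2(w\lambda+b_1\psi_1+b_2\psi_2-c\delta)\ge0$.

(b) Take a general curve $E$ of genus one, with a marked point and a second general point $x$. Identify $x$ with a moving point $y\in E$. These families cover a dense subset of $\Delta_0$. On each of them $\lambda$, $\psi_1$ and $\delta_0$ have degrees $0$, $1$ and $-2$, so the line bundle has degree $b_1+2n$. The fiber at $y=x$ has a singular elliptic tail.
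\end{proof}

\subsection{A Koecher principle}

\begin{proposition}\label{Pkoecher}
Let $g\ge3$, and let $\pi:Y\to\Mb_g$ be a cover with \'etale locus $U$. Suppose that $U$ has sections over $\N_1^\ct,\dots,\N_{g-1}^\ct$ which agree on $\N_0^\ct$. Then the resulting rational section over $\N_0$ is defined at the generic point $y$ of the divisor $\{j_1=\infty\}$.
\end{proposition}

\begin{proof}
The cover is separable and $\lambda$ is big. So for some $w>0$ there is $\phi\in H^0(Y,\pi^*\lambda^w)$ which, in a local trivialization of $\lambda$, generates the function field of $Y$ over that of $\Mb_g$.

The completed strict local ring of $\Mb_g$ at $y$ is $R=k'[[q,s_1,\dots,s_{g-1}]]$, for a field $k'$. Here $q$ is an equation of $\Delta_0$, and $s_l$ smooths the $l$th node of the chain. Sections of $U$ lift uniquely to infinitesimal neighborhoods. We thus obtain an $R$-algebra homomorphism
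\[
\rho:\cO(Y_R)\to k'((q))[[s_1,\dots,s_{g-1}]],\qquad \rho(\phi)=\sum c_{n,m}\,q^ns^m .
\]
Let $\Lambda\subset\ZZ\times\ZZ_{\ge0}^{g-1}$ be the set of $(n,m)$ with $c_{n,m}\neq0$.

It suffices to show that $n$ is bounded below on $\Lambda$. Indeed, $\rho(\phi)$ then lies in the fraction field of $R$, and hence so does the image of $\rho$. This image is integral over $R$, so it equals $R$, and Lemma \ref{Lsections}(c) applies.

\step{Leading terms.}
Fix $i$, and let $\Lambda_i$ be the image of $\Lambda$ under the projection which forgets $m_i$. Order both sets coordinatewise. Given $(m_l)_{l\ne i}$, the ideal $I=(s_l^{m_l+1}:l\ne i)$ defines a thickening of $\N_i$. On the compact type part of this thickening, $\phi$ pulls back to a section of $\lambda^w$. Its expansion at $y$ is $\rho(\phi)\bmod I$, and it has a pole of finite order along $q=0$. It follows that only finitely many elements lie below a given element of $\Lambda_i$, or of $\Lambda$.

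Suppose $(n,(m_l)_{l\ne i})$ is minimal in $\Lambda_i$, and let $m_i$ be the least integer with $(n,m)\in\Lambda$. By minimality, $q^{-n}\rho(\phi)\bmod I$ is regular at $y$. Modulo $(I,q)$, it equals $\prod_{l\ne i}s_l^{m_l}$ times a series in $s_i$ of order $m_i$.

Let $\Gamma\subset\N_i$ be the prime divisor given by $q=0$ near $y$. Remove from $\N_i$ the other irreducible components of the preimage of $\Delta_0$; when $i=1$, this removes only singular curves from the genus one factors. At each remaining point of $\Gamma$, a local equation $q$ of $\Delta_0$ and the $s_l$ with $l\ne i$ form a regular sequence. So the ideals $(I,q^r)$ and $(I,q,\prod_{l\ne i}s_l^{m_l})$ have no embedded components, and membership in them can be tested at the generic point of $\Gamma$. The regularity and the divisibility just found therefore hold along all of $\Gamma$.

The coefficient of $q^n\prod_{l\ne i}s_l^{m_l}$ is thus a nonzero section on $\Gamma$ of
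\[
w\lambda-n\delta_0+\sum_{l\ne i}m_l\nu_l ,
\]
where $\nu_l$ is the conormal class of the $l$th node. It vanishes to order $m_i$ along $s_i=0$. Restrict it to the genus two factor, over a general point of the other factors. Lemma \ref{Lorder} gives, with $m_g=0$,
\begin{equation}\label{Econvex}
m_1\le m_2+2n\quad\text{if }i=1,\qquad\quad
2m_i\le m_{i-1}+m_{i+1}+\tfrac{2w}5\quad\text{if }2\le i\le g-1 .
\end{equation}

\step{The bound.}
Now let $(n,m)$ be minimal in $\Lambda$. We claim that it satisfies \eqref{Econvex} for every $i$. Choose a minimal element of $\Lambda_i$ below the image of $(n,m)$, and lift it to $(n',m')\in\Lambda$ with $m'_i$ least. Minimality of $(n,m)$ forces $m_i\le m_i'$. All other coordinates of $(n',m')$ are at most those of $(n,m)$. So the $i$th inequality for $(n',m')$ implies the one for $(n,m)$.

Adding the inequalities gives $-2n\le -m_{g-1}+2(g-2)w/5$. Every element of $\Lambda$ lies above a minimal one, so $n\ge-(g-2)w/5$ on $\Lambda$.
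\end{proof}

\subsection{Connectedness of the $p$-rank zero stratum in covers}

\begin{theorem}\label{Tconn}
Let $g\ge2$, and let $Y\to\Mb_g$ be a proper surjective morphism with $Y$ integral. Then the $p$-rank zero locus of $Y$ is connected.
\end{theorem}

\begin{proof}
We use induction on $g$, for all algebraically closed fields $k$ at once. Lemma \ref{Lbase} is the base case. Let $g\ge3$. We may assume that $Y$ is a Galois cover, with group $G$.

Let $H\subset G$ be the stabilizer of a connected component of $Y^0$. This component surjects onto $\Mb_g^0$, since the latter is connected. The group $H$ contains the inertia group of each of its points, and is transitive on each of its geometric fibers. Its image in $Y/H$ is therefore a section $\sigma$, over $\Mb_g^0$, of the \'etale locus $U\subset Y/H$. We will produce a section of $U$ over $\Delta_0$. By Lemmas \ref{Ldelta0} and \ref{Lsections}(a), the cover $Y/H$ then has degree one. So $H=G$, and $Y^0$ is connected.

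\step{Step 1: $\sigma$ extends to a rational section over $\N$.}
By induction, $Z=\Mb_{g-1;1}^0$ is universally connected in $\Mb_{g-1;1}$. Choose a point $z\in Z$ whose curve has an elliptic tail $E$. The map $\Mb_{1;1}\times\{z\}\to\Mb_g$ also factors through $\{E\}\times\Mb_{g-1;1}$. Apply Lemma \ref{Lsections}(a) to this last stack. It shows that $\sigma$ extends along $\Mb_{1;1}\times\{z\}$ to a neighborhood of the supersingular points. By Lemma \ref{Lsections}(b), it then extends over $O\times Z$, for an open $O\subset\Mb_{1;1}$ which contains all supersingular points.

Let $U_1$ be the connected component of $U\times_{\Mb_g}\N$ which contains this section. It is irreducible, and $U_1\to O$ has a section, so the geometric generic fiber of $U_1\to O$ is connected. Lemma \ref{Lsections}(a), applied over the geometric generic point of $O$, shows that $U_1$ has degree one over $\N$.

\step{Step 2: the polar locus in $\N$ is empty.}
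The polar locus is a divisor by Lemma \ref{Lsections}(c), and it misses $O\times Z$. By Lemma \ref{Ldivisors}, it consists of the fibers $\{j\}\times\Mb_{g-1;1}$ for $j$ in a finite set $J$, together with possibly $\Mb_{1;1}\times\Delta_0$.

There are two maps $\N_0\to\N$, given by the two ends of the chain. The two pullbacks of the rational section agree on $\N_0^0$, so they are equal. Compare their polar loci. One finds that either the polar locus in $\N$ is empty, or $J=\{\infty\}$ and $\Mb_{1;1}\times\Delta_0$ is polar too. In both cases the section is defined on $\N^\ct$. It therefore gives sections over the $\N_i^\ct$ which agree on $\N_0^\ct$. Proposition \ref{Pkoecher} shows that $\infty\notin J$, and this excludes the second case.

\step{Step 3: descent to $\Delta_1$.}
The stack $\N\times_{\Mb_g}\N$ is the disjoint union of $\N$ and $\Mb_{1;1}\times\Mb_{g-2;2}\times\Mb_{1;1}$. Both parts are connected and contain curves of $p$-rank zero. So the two pullbacks of the section agree, and it descends to $\Delta_1$.

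\step{Step 4: extension to $\Delta_0$.}
Let $Z'\subset\N'$ be the preimage of $\Delta_1$. It is the union of two irreducible divisors which meet, so it is connected. One of them consists of the curves with an elliptic tail. The other is the image of the tautological section of $\N'\to\Mb_{g-1;1}$. Moreover, $Z'$ contains the whole fiber over any point of $\Mb_{g-1;1}$ with two elliptic tails.

By Lemma \ref{Lsections}(b), the section over $Z'$ extends to a rational section over $\N'$, whose polar divisor misses $Z'$. But every prime divisor of $\N'$ meets $Z'$. A divisor which dominates $\Mb_{g-1;1}$ meets the fiber above. The preimage of a divisor of $\Mb_{g-1;1}$ meets the tautological section. The remaining prime divisors lie in the boundary, and contain curves with an elliptic tail. So the section is defined on all of $\N'$.

Each connected component of $\N'\times_{\Mb_g}\N'$ is a copy of $\N'$, of $\Mb_{g-2;4}$, or of $\Mb_{i;2}\times\Mb_{g-1-i;2}$ with $1\le i\le g-2$. Each of these contains curves with an elliptic tail. As in Step 3, the section descends to $\Delta_0$.
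\end{proof}

\section{Local structure of the $p$-rank strata}\label{Slocal}

In this section $g\ge3$.

\subsection{Transversality}

Call a smooth curve \emph{transverse} if $\mu$ is injective on the subspace $\KK\cdot\EE\subset\Sym^2\EE$. This is an open condition on $\M_g$, because $\KK\cdot\EE$ is the kernel of $\Sym^2\EE\to\Sym^2\EE^{(p)}$. A curve with $a\le1$ is transverse.

\begin{proposition}\label{Ptrans}
The locus of curves in $\M_g^0$ which are not transverse has dimension at most $2g-5$.
\end{proposition}

\begin{proof}
Let $T$ be an integral subscheme of the $p$-rank zero locus of an \'etale chart of $\M_g$, with $\dim T\ge2g-4$. Let $L$ be a separable closure of $k(T)$, and let $C/L$ be the generic curve. We assume $a\ge2$ and show that $C$ is transverse. Orders of zeros and poles, and $p$th roots, are taken over $\bar L$. We write $H^0(D)$ for $H^0(C,\cO(D))$.

\step{Derivations.}
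Frobenius is nilpotent on $H^1(C,\cO_C)$, so it kills a nonzero class $(\xi_{ij})$. Write $\xi_{ij}^p=f_i-f_j$ with $f_i$ regular. The $df_i$ glue to a regular exact differential $\omega$. It is nonzero, since otherwise the $f_i^{1/p}$ would split $(\xi_{ij})$. Let $Z$ be its divisor, and define $\partial$ by $d\phi=(\partial\phi)\omega$. Division by $\omega$ identifies $\EE$ with $H^0(Z)$, and $\KK$ with
\[
K=\{\phi\in H^0(Z):\partial^{p-1}\phi=0\}.
\]

Consider the $k$-derivations $\delta$ of $L(C)$ such that $\delta L\subset L$ and $\delta f_i\in L$. This condition does not depend on $i$. These derivations form an $L$-vector space of dimension $\dim T+1$, and they commute with $\partial$.

Near a closed point $z$, choose an \'etale coordinate $t$ and write $\omega=u\,dt$. Let $\delta_0$ be the derivation which equals $\delta$ on $L$ and kills $t$; it preserves $\cO_{C,z}$. With a prime denoting $d/dt$, we have
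\[
\delta=\delta_0+v\partial,\qquad v=\delta f_i-\delta_0f_i\in\cO_{C,z},\qquad v'=-\delta_0u .
\]
So $\delta$ is regular outside $Z$, and its polar part is given by an element $v\in H^0(\cO_Z)$. Up to sign, this polar part represents the Kodaira--Spencer class of $\delta|_L$. Since $T\to\M_g$ is unramified and $C$ has no vector fields, the map $\delta\mapsto v$ is injective. Its image
\[
\Theta\subset H^0(\cO_Z)
\]
therefore has codimension at most one. We record three properties.
\begin{itemize}
\item[(I)] If $\phi,\psi\in K$ and $v\in\Theta$, then $\sum_{z\in Z}\Res_z(v\phi\psi\omega)=0$.
\item[(II)] If $\phi\in H^0(Z)$, and $v\phi$ is regular along $Z$, then $\delta\phi\in H^0(Z)$.
\item[(III)] Let $z$ be a simple point of $Z$ whose idempotent $e_z$ lies in $\Theta$. Suppose all elements of $K$ are regular at $z$. Then $d\phi$ vanishes at $z$ for all $\phi\in K$, and $K$ contains no function of degree two.
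\end{itemize}
Property (I) says that $\langle\nabla\KK,\KK\rangle=0$, which holds because $\DD$ is horizontal and Lagrangian. Property (II) follows from the identity $(\delta\phi)\omega=\delta_0(\phi u)\,dt+d(v\phi)$.

For (III), take $v=e_z$. By (II), and because $\delta$ commutes with $\partial$, we have $\delta\phi\in K$. So $\delta\phi$ is regular at $z$, and hence so is $\partial\phi$. If $\phi$ had degree two, the canonical divisor $Z$ would be a sum of fibers of $\phi$. Then $\phi$ would be unramified at $z$, a contradiction.

\step{Multiple zeros.}
Let $z\in Z$ have multiplicity $m$. The ring $\cO_{C,z}$ has a uniformizer $\varpi=t^r-c$, with $c\in L$ and $r\geq 1$ a power of $p$. Then $u$ is a unit times $\varpi^{m/r}$, so
\begin{equation}\label{Ev}
v'\equiv (m/r)\,\delta(c)\,u/\varpi \pmod u .
\end{equation}
It follows that the image $\Theta_z$ of $\Theta$ in $\cO_{Z,z}$ has dimension at most $1+\lfloor m/p\rfloor$. Indeed, if $p\nmid m$, then $r=1$ and $v'\equiv0\bmod\varpi^{m-1}$. If $p\mid m$, then $v'\bmod u$ lies in a fixed line, and the kernel of $d/dt$ on $\cO_{Z,z}$ has dimension $m/p$.

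Call $z$ \emph{defective} if $m>1+\lfloor m/p\rfloor$. If $p=2$, then $m$ is even and the elements of $K$ are squares. So a zero which is not defective has $m=1$ if $p$ is odd, and $m=2$ if $p=2$. A pole of an element of $K$ at such a zero has order exactly $m$. Since $\codim\Theta\le1$, there are two possibilities.

\smallskip
(A) There is exactly one defective zero $x$. Its multiplicity is $m=2$ with $p$ odd, or $m=p=3$, or $m=4$ with $p=2$. Moreover $\Theta=\Theta_x\oplus\bigoplus_{z\ne x}\cO_{Z,z}$, with $\dim\Theta_x=m-1$. Property (I), with $\phi=\psi$, gives $K\subset H^0(mx)$.

\smallskip
(B) No zero is defective. Let $h$ be a general element of $K$, let $P$ be its polar divisor, and put $B=Z-P$. The map sending $\phi$ to the polar part of $\phi h\omega$ is injective on $K/L$. By (I), its image annihilates $\Theta$. Hence
\[
K=\langle1,h\rangle,\qquad \Theta=\Big\{v:\sum_{z\in P}\Res_z(vh^2\omega)=0\Big\}.
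\]
The kernel of $\KK\otimes\EE\to H^0(\omega_C^2)$ consists of the tensors $h\omega\otimes\phi\omega-\omega\otimes h\phi\omega$ with $\phi\in H^0(B)$. So $C$ is transverse if $h^0(B)=1$.

\step{Case 1: $p=2$.}
Write $Z=2Z_0$. The elements of $K$ are squares of elements of $H^0(Z_0)$. If $g=3$, then $\deg Z_0=2$. So $K=\langle1,h\rangle$, where $h$ has polar divisor $Z$, and $C$ is transverse as in (B).

Let $g\ge4$. The hyperelliptic curves of $2$-rank zero have $g-1$ moduli \cite[Cor.\ 1.3]{PZ}, and $g-1<2g-4$. So $C$ is not hyperelliptic, and this rules out (A).

In case (B), write $P=2P_0$. Each $\delta h$ is a square, since $\partial\delta h=\delta\partial h=0$. Locally $\delta h=\delta_0h$, so $\delta h$ is regular outside $P_0$. At $z\in P_0$ the function $hu$ is a unit, and so $\delta h\equiv v'h/u$ modulo $h\cO_{C,z}$. Thus $\delta h$ has a pole of order at most four at $z$, and its coefficient in order four is a fixed nonzero multiple of $v'(z)$. The vectors $(v'(z))_{z\in P_0}$ span a space of dimension at least $\deg P_0-1$. Taking square roots of $1$, $h$ and the $\delta h$, we get $h^0(P)\ge\deg P_0+1$. The divisor $P$ is special and nonzero, so Clifford's theorem forces $P=Z$. Hence $B=0$.

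\step{Case 2: $p$ is odd and (A) holds.}
We show that this cannot occur. Let $h\in K$ be nonconstant. Since $2g-2>m$, there are zeros other than $x$, and (III) applies to all of them. So $\partial h$ is regular outside $x$, and $\deg h\ne2$. This leaves $p=m=\deg h=3$. Then $h^0(2x)=1$, because $2$ and $3$ cannot both be pole orders at $x$ when $g\ge2$.

The function $\partial h$ is killed by $\partial$, so it is a cube. Its pole at $x$ has order at most six. It is therefore a constant $b$, and $b\ne0$ since $h$ is not a cube.

As $\dim\Theta_x=2$, some $\delta$ has $v'\not\equiv0\bmod u$ at $x$. By \eqref{Ev}, $r=3$ and $\delta(c)\ne0$. So $\delta h=\delta_0h+vb$ has a pole of order exactly six at $x$, and no other pole. The function $\delta h-(\delta b/b)h$ has the same poles, and is killed by $\partial$. Its cube root contradicts $h^0(2x)=1$.

\step{Case 3: $p$ is odd and (B) holds.}
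Now $Z=P+B$ is reduced, and we may assume $B\ne0$. We have $\Theta=L^B\oplus\Theta_P$, where $\Theta_P\subset L^P$ is a hyperplane whose equation involves every coordinate. By (III), $dh$ vanishes on $B$, and $d=\deg P\ge3$. Note that $\deg B=2g-2-d$.

Let $C'$ be obtained from $C$ by making an ordinary cusp at each point of $B$. Its arithmetic genus is $g+\deg B$. The coordinate ring $R$ of $C'-P$ consists of the functions $\phi$ which are regular outside $P$ and for which $\partial\phi$ is regular on $B$. Filter $R$ by the order of the poles along $P$, and embed $\gr_nR$ in $L^P$ by $\phi\mapsto(\phi/h^n)|_P$. By Riemann--Roch,
\begin{equation}\label{Egaps}
h^1(C',\cO(rP))=\sum_{n>r}\codim\gr_nR\qquad(r\ge0).
\end{equation}

Since $h\in R$, the spaces $\gr_nR$ are nonzero and increase with $n$. The derivations with $v\in\Theta_P$ preserve $R$. Applying them to $h$ gives $\gr_3R\supset\epsilon\Theta_P$, where $\epsilon=(\partial h/h^3)|_P$ is invertible. Since $d\ge3$, the products of two elements of $\Theta_P$ span $L^P$, and so $\gr_6R=L^P$. Now \eqref{Egaps} with $r=0$ gives $g+\deg B\le2(d-1)+3$, that is,
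\begin{equation}\label{Ed}
d\ge g-1 .
\end{equation}

Suppose, for a contradiction, that $H^0(B)$ contains a nonconstant function $h_1$. Let $B_1\le B$ be its polar divisor.

We claim that $dh_1$ does not vanish on all of $P$. Otherwise $h_1$ lies in the ring $R_1$ defined like $R$, but with cusps on $P$ and poles on $B_1$. The derivations with $v=e_z$, for $z\in B_1$, preserve $R_1$. Applying them to $h_1$ gives $\gr_3R_1=L^{B_1}$. The analogue of \eqref{Egaps} then yields $g+d\le2(\deg B_1-1)\le 2(2g-3-d)$. So $d\le g-2$, contrary to \eqref{Ed}. This proves the claim.

Let $v\in\Theta_P$ and $\phi\in H^0(P)$. By (II), the differential $(\delta h_1)\omega$ is regular. The residue theorem for $\phi(\delta h_1)\omega$ gives
\[
\sum_{z\in P}v(z)\Res_z(\phi\,dh_1)=0 .
\]
So the vector $(\Res_z\phi\,dh_1)_{z\in P}$ is a multiple of the equation of $\Theta_P$. Taking $\phi=h$ and using the claim, we see that $dh_1$ vanishes nowhere on $P$. It follows that $h^0(P)=2$. By Riemann--Roch, $2\le h^0(B)=g+1-d$, so equality holds in \eqref{Ed}.

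Equality requires $\gr_5R\ne L^P$. Applying two derivations with $v_1,v_2\in\Theta_P$ to $h$ gives the element $3\epsilon^2v_1v_2$ of $\gr_5R$. Hence $p=3$. Moreover $h^1(C',\cO(4P))\ne0$ by \eqref{Egaps}. By duality, the line bundle $\omega_C(2B-4P)\cong\cO(3B-3P)$, which has degree zero, has a nonzero section. Since $C$ has $3$-rank zero, $B$ and $P$ are linearly equivalent. As $h^0(P)=2$, the divisor $B$ is a fiber of $h$. This is impossible, because $B$ is reduced and $dh$ vanishes on $B$. Therefore $h^0(B)=1$.
\end{proof}

\begin{lemma}\label{Lsmooth}
Let $C$ be a smooth curve of $p$-rank zero with $a=1$, and let $0\le f\le g$. The reduced locus in $\M_g$ of $p$-rank at most $f$ is smooth of codimension $g-f$ at $C$.
\end{lemma}

\begin{proof}
At $C$, the $p$-linear Frobenius $F$ of $\HH/\EE$ is nilpotent with a single Jordan block. So near $C$ there is a basis of the form $\xi_i=F^i\xi_0$, $0\le i<g$. Write $F\xi_{g-1}=\sum c_i\xi_i$. The $p$-rank is at most $f$ exactly where $c_0=\dots=c_{g-f-1}=0$.

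Frobenius lifts to an isomorphism $(\HH/\EE)^{(p)}\to\DD$, which takes $\xi_{g-1}^{(p)}$ to a horizontal section of $\HH$. This section lifts $\sum c_i\xi_i$, and its value at $C$ is a nonzero $\omega\in\EE$. Applying $\nabla$ shows that $dc_i=\pm\mu(\omega\cdot\xi_i^\vee)$ at $C$, where $(\xi_i^\vee)$ is the dual basis of $\EE$. These quadratic differentials are linearly independent.
\end{proof}

\subsection{Branches of the $p$-rank zero stratum}

Fix $N\ge3$ prime to $p$. Let $\A$ be the moduli scheme of principally polarized abelian varieties of dimension $g$ with symplectic level $N$ structure. Following \cite{EvdG}, let $\mathcal F\to\A$ be the bundle of complete flags $\EE_1\subset\dots\subset\EE_g=\EE$. On $\mathcal F$, define a second flag in $\HH$ by
\[
\DD_{g+i}=V^{-1}(\EE_i^{(p)}),\qquad\DD_{g-i}=\DD_{g+i}^\perp\qquad(0\le i\le g).
\]
Let $\mathsf B$ be a Borel subgroup of $\mathsf G=\Sp_{2g}$. The pair of flags defines a morphism $\mathcal F\to[\mathsf B\backslash\mathsf G/\mathsf B]$.

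Consider the element $w$ of the Weyl group of $\mathsf G$, viewed in $S_{2g}$, with $w(1)=1$ and $w(i)=g+i-1$ for $2\le i\le g$. Let $\cZ\subset\mathcal F$ be the preimage of its Schubert variety. By the tableau criterion for the Bruhat order, the points of $\cZ$ are the flags with
\begin{equation}\label{Eflag}
\EE_1=\DD_1\qquad\text{and}\qquad V(\EE_i)\subset\EE_{i-1}^{(p)}\quad(1\le i\le g).
\end{equation}

\begin{lemma}\label{Lnormal}
The scheme $\cZ$ is normal of pure dimension $g(g-1)/2$. If $X^\circ$ is \'etale over the transverse locus of $\M_g\times_{\A_g}\A$, then $X^\circ\times_\A\cZ$ is normal. In both schemes the points with $a=1$ are dense.
\end{lemma}

\begin{proof}
Schubert varieties are normal \cite[Thm.\ 3.2.2]{BK}. The element $w$ has length $g(g-1)/2$, and $a=1$ on its open cell. Also $\dim\mathcal F=\dim\mathsf G/\mathsf B$. So it suffices to show that $S\times_\A\mathcal F\to[\mathsf B\backslash\mathsf G/\mathsf B]$ is smooth for $S=\A$ and for $S=X^\circ$.

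The flag $\DD_\bullet$ is horizontal. If we trivialize $\HH$ to first order by $\nabla$, then $\DD_\bullet$ is constant, and we take $\mathsf B$ to be its stabilizer. We must show that the first order motions of $\EE_\bullet$, together with the Lie algebra of $\mathsf B$, span the tangent space of $\mathsf G/\mathsf B$. The fibers of $\mathcal F\to\A$ account for all motions which fix $\EE$. What remains is the tangent space $(\Sym^2\EE)^\vee$ of the Lagrangian Grassmannian.

The Lie algebra of $\mathsf B$ contains the symmetric bilinear forms on $\HH/\DD$. Their restrictions to $\EE$ make up the annihilator of $\KK\cdot\EE$. So it is enough that the tangent space of $S$ surject onto $(\KK\cdot\EE)^\vee$. This is clear for $\A$, and for $X^\circ$ it is the definition of transversality.
\end{proof}

\begin{lemma}\label{Lbranches}
The image of $\cZ$ in $\A$ is $\A^0$, and the fiber over a point of $\A^0$ with $a=1$ is a single point. There is a locally closed subset $\cB\subset\A^0$ with the following properties.
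\begin{enumerate}
\item The fibers of $\cZ$ over $\A^0-\cB$ are connected.
\item The preimage of $\cB$ in $\cZ$ is the disjoint union of two relatively closed subsets, each of which maps bijectively to $\cB$.
\item Each component of $\cB$ has codimension $g+1$ in $\A$, and $\cB$ contains no complete curve.
\end{enumerate}
\end{lemma}

\begin{proof}
At a geometric point, regard $V$ as a $p^{-1}$-linear map $\HH\to\EE$. Condition \eqref{Eflag} makes $V$ nilpotent, so $\cZ$ lies over $\A^0$. Fix a geometric point of $\A^0$. Define a perfect pairing $\beta$ on $\DD\times\EE$ by $\beta(x,Vy)=\langle x,y\rangle$. It is linear in the first variable and $p$-linear in the second. The annihilator of $\KK$ is $V\EE$.

The condition $\EE_1=\DD_1$ says that $\EE_1$ is spanned by some $x\in\KK$, and that $\EE_{g-1}$ is the hyperplane $H_x=\ker\beta(x,\cdot)$. This hyperplane contains $V\EE$. So the fiber of $\cZ$ maps to
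\[
Q=\{[x]\in\mathbb P(\KK):\beta(x,x)=0\},
\]
and its fiber over $[x]$ is the variety of $V$-stable complete flags in $H_x/\langle x\rangle$. For a nilpotent operator such a variety is nonempty and connected, as one sees by induction, projecting to the first step of the flag. It is a point if the operator has a single Jordan block.

If $a=1$, then $\KK\subset V\EE$, so $Q$ and the fiber of $\cZ$ are points. If $a\ge3$, then $Q$ is a hypersurface or all of $\mathbb P(\KK)$, so it is connected. Suppose $a=2$. Since $g\ge3$, we have $V\EE\ne0$, and hence $\KK\cap V\EE\ne0$. So $\beta$ has rank at most one on $\KK\times\KK$. If the rank is zero, then $Q=\mathbb P^1$. If the rank is one, then $Q$ consists of the left kernel $\KK_1$ and the right kernel $\KK_2=\KK\cap V\EE$.

Let $\cB$ be the locus where $a=2$, the rank is one, and $\KK_1\ne\KK_2$. It is open in the locus $\{a\ge2\}$ of $\A^0$, and (a) holds. At a point of $\cB$, the operator $V$ on $\EE$ has Jordan blocks of sizes $g-1$ and $1$. If $x$ spans $\KK_1$, then $H_x=\KK_1\oplus V\EE$. If $x$ spans $\KK_2$, then $H_x\cap\KK=\KK_2$. In both cases $H_x/\langle x\rangle$ has a single block. This proves (b), the two subsets being $\{\EE_1=\KK_1\}$ and $\{\EE_1=\KK_2\}$.

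On $\cZ$, the locus $\{a\ge2\}$ is the union of the zero sets of the maps of line bundles $\EE_i/\EE_{i-1}\to(\EE_{i-1}/\EE_{i-2})^{(p)}$, for $2\le i\le g$. It thus has pure codimension one. Together with (b), this gives the codimension of $\cB$.

Finally, consider a smooth complete curve mapping to $\cB$. After pullback by a power of Frobenius, $\KK_1$, $\KK_2$ and the $V^i\EE$ are subbundles of $\EE$. Let $d_i=\deg\KK_i$, and put $H=\KK_1\oplus V\EE$. In the sequence of line bundles
\[
\EE/H,\quad V\EE/V^2\EE,\quad\dots,\quad V^{g-2}\EE=\KK_2 ,
\]
the map $V$ identifies each term with the Frobenius pullback of the next. So their degrees are $p^{g-2}d_2,\dots,pd_2,d_2$. The pairing $\beta$ trivializes $\KK_1\otimes(\EE/H)^{(p)}$ and $\KK_2\otimes\KK_1^{(p)}$. Hence $d_1+p^{g-1}d_2=0=d_2+pd_1$, and so $d_1=d_2=0$. Thus $\deg\EE=0$. Since $\lambda$ is ample, the map to $\cB$ is constant.
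\end{proof}

\section{Monodromy}\label{Smono}

\begin{theorem}\label{Tmain}
Let $p$ be any prime, let $g\ge3$ and let $0\le f\le g$. If $X\to\M_g$ is a connected finite \'etale cover, then $X^f$ is irreducible. Consequently, for every nonempty open substack $S\subset\M_g^f$, the homomorphism $\pi_1(S)\to\pi_1(\M_g)$ is surjective.
\end{theorem}

\begin{proof}
The second assertion follows from the first, because every connected finite \'etale cover of $\M_g$ then stays connected over $S$. For the first, we may replace $X$ by a larger connected cover. So we assume that $X$ is a scheme with a level $N$ structure.

Let $X^+$ be the normalization of $\A$ in $X$. It is a normal variety of dimension $3g-3$, finite over $\A$. By Zariski's main theorem, it contains $X$ as an open subset. Let $X^\circ\subset X$ be the transverse locus, and let $W=(X^+)^0$.

\step{The set $W$ is complete and connected.}
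Let $\bar X$ be the normalization of $\Mb_g$ in $X$. The Torelli map induces a proper surjection $\bar X^\ct\to X^+$. So $W$ is the image of $\bar X^0$, which is connected by Theorem \ref{Tconn}.

Points of $W-X$ lie over products of two Jacobians of $p$-rank zero, of dimensions $i$ and $g-i$. Such products have $2g-5$ moduli if $i\in\{1,g-1\}$, and $2g-6$ otherwise. Together with Proposition \ref{Ptrans}, this gives
\begin{equation}\label{Esmall}
\dim(W-X^\circ)\le2g-5 .
\end{equation}

\step{Separating the branches.}
Let $\cZ\to\widetilde\cZ\to\A$ be the Stein factorization. By Lemmas \ref{Lnormal} and \ref{Lbranches}, $\widetilde\cZ$ is normal of pure dimension $g(g-1)/2$. Put $\widetilde W=X^+\times_\A\widetilde\cZ$. It is finite and surjective over $W$. We claim that its irreducible components are pairwise disjoint.

Over $X^\circ$ this follows from Lemma \ref{Lnormal}. Indeed, $X^\circ\times_\A\cZ$ is normal, and its map to $X^\circ\times_\A\widetilde\cZ$ is proper and surjective with connected fibers.

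In general, $\widetilde W$ is the preimage of the diagonal under $X^+\times\widetilde\cZ\to\A\times\A$. Since $\A$ is smooth, $\widetilde W$ is locally defined by $g(g+1)/2$ equations in the normal scheme $X^+\times\widetilde\cZ$. The completed local rings of this scheme are domains, and
\[
(3g-3)+\tfrac{g(g-1)}2-\tfrac{g(g+1)}2=2g-3 .
\]
So each component of $\widetilde W$ has dimension at least $2g-3$. By Grothendieck's theorem, the spectrum of the completed local ring of $\widetilde W$ at a closed point cannot be disconnected by removing a closed subset of dimension at most $2g-5$. If two components passed through the point, then removing the part over $W-X^\circ$ would disconnect it. This contradicts \eqref{Esmall}, and proves the claim.

\step{The case $f=0$.}
Suppose that $W$ is reducible. Since it is connected, it has two distinct irreducible components $W_1$ and $W_2$ which meet, say at $x$. Choose components $\widetilde W_1$ and $\widetilde W_2$ of $\widetilde W$ which map onto them. These are disjoint. By Lemma \ref{Lbranches}(a), all of $W_1\cap W_2$ therefore lies over $\cB$.

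Let $T$ be an irreducible component through $x$ of the preimage of $\cB$ in $X^+$. Since $\A$ is smooth, Lemma \ref{Lbranches}(c) gives
\[
\dim T\ge(3g-3)-(g+1)>0 .
\]
By Lemma \ref{Lbranches}(b), the preimage of $T$ in $\widetilde W$ consists of two disjoint homeomorphic copies of $T$. Over $x$, one copy meets $\widetilde W_1$ and the other meets $\widetilde W_2$. Each copy is connected, so it lies in the component which it meets. Hence $T\subset W_1\cap W_2$.

Thus $W_1\cap W_2$ is complete of positive dimension, and it maps to $\cB$ with finite fibers. This contradicts Lemma \ref{Lbranches}(c). So $W$ is irreducible, and so is its nonempty open subset $X^0$.

\step{The general case.}
Let $X_1$ be an irreducible component of $X^f$. Its closure in $X$ maps onto the closure of a component of $\M_g^f$. By Section \ref{Sprank}, the latter contains a component of $\M_g^0$. Since $X^0$ is irreducible of dimension $2g-3$, the closure of $X_1$ contains all of $X^0$.

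By \eqref{Esmall} and Lemma \ref{Lnormal}, some point of $X^0$ has $a=1$. At this point the locus of $p$-rank at most $f$ in $X$ is smooth of dimension $2g-3+f$, by Lemma \ref{Lsmooth}. So only one component of $X^f$ has the point in its closure, and $X_1=X^f$.
\end{proof}

\begin{remark}\label{Rgenus2}
Theorem \ref{Tmain} is false for $g=2$ and $f\le1$, although $\M_2^1$ has full symplectic monodromy. The coarse space $M_2$ is affine, because the boundary of $M_2$ in $\A_2^*$ supports an ample divisor. Choose a closed integral curve $T\subset M_2$ which meets the ordinary locus, and a place at infinity of $T$. The ideal of the non-ordinary locus restricts to a nonzero ideal on $T$. By Riemann--Roch, it contains a function $\phi$ whose restriction has a pole of order prime to $p$ at this place. Then $y^p-y=\phi$ defines a connected \'etale cover of $\M_2$ which splits completely over $\M_2^1$ and $\M_2^0$.
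\end{remark}

\section{Applications}\label{Sapp}

Throughout this section, $g\ge3$ and $0\le f\le g$. The abelian level covers of $\M_g$ are connected \cite[Sec.\ 5]{DM}. For these covers, Theorem \ref{Tmain} recovers \cite[Thm.\ 4.5]{AP08} in this range of $g$. The following statements involve arbitrary covers.

\subsection{Geometric applications}

Let $\Pi_g$ be the fundamental group of a closed oriented surface of genus $g$, and let $G$ be a finite group of order prime to $p$. Let ${}_G\M_g$ be the stack of curves $C$ with a surjection $\pi_1(C)\to G$, taken up to conjugation.

\begin{application}\label{Ahurwitz}
The irreducible components of $({}_G\M_g)^f$ are in bijection with the orbits of the mapping class group on the conjugacy classes of surjections $\Pi_g\to G$. In particular, their number depends neither on $f$ nor on $p$.
\end{application}

\begin{proof}
By \cite[Sec.\ 5]{DM}, the stack ${}_G\M_g$ is finite \'etale over $\M_g$, and its connected components correspond to these orbits. Apply Theorem \ref{Tmain} to each of them.
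\end{proof}

\begin{application}\label{Acoh}
Let $S\subset\M_g^f$ be a nonempty open substack. Let $\mathcal V$ be a lisse sheaf on $\M_g$ with finite or $\ell$-adic coefficients. Then $\mathcal V$ has the same monodromy group on $S$ as on $\M_g$, and the map $H^1(\M_g,\mathcal V)\to H^1(S,\mathcal V)$ is injective.
\end{application}

\begin{proof}
The first assertion is immediate from Theorem \ref{Tmain}. The map on $H^1$ is inflation along a surjection of fundamental groups, so it is injective.
\end{proof}

\subsection{An arithmetic application}

\begin{application}\label{Acheb}
Let $\FF$ be a finite field of characteristic $p$. Let $X\to\M_{g,\FF}$ be a geometrically connected finite \'etale Galois cover with group $G$, and let $\Omega\subset G$ be stable under conjugation. Count curves over $\FF_q\supset\FF$ with weight $1/|{\rm Aut}|$. As $q\to\infty$, the proportion of curves in $\M_g^f(\FF_q)$ whose Frobenius class lies in $\Omega$ is
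\[
\frac{|\Omega|}{|G|}+O(q^{-1/2}),
\]
where the implied constant depends only on $X$.
\end{application}

\begin{proof}
The bases of $H^0(\omega_C^{3})$ form a ${\rm GL}_{5g-5}$-torsor over $\M_g$ whose total space is a scheme. Passing to this scheme turns weighted proportions into proportions of rational points. By Theorem \ref{Tmain}, the pullback of $X^f$ to it is geometrically irreducible. The estimate is then the Chebotarev density theorem, applied to the smooth locus.
\end{proof}

\end{document}
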